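\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Steady water waves of extreme form: non-uniqueness and two stagnation points per period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two-dimensional irrotational steady gravity waves on deep water are studied near the Stokes wave of greatest height. Treating the logarithm of the distance to each crest as time, we reduce the problem to a finite dimensional system. As an application, we prove that there are infinitely many other periodic waves of extreme form. Some of them have two stagnation points per minimal period, and some have no axis of symmetry.
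\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two-dimensional periodic steady gravity waves on irrotational water of infinite depth, without surface tension. Our interest is in waves of extreme form, that is, waves with stagnation points on the surface. The classical example is the Stokes wave of greatest height, obtained in \cite{To78} as a limit of the smooth waves from \cite{KN}. Its crests are corners of $120^\circ$ (see \cite{AFT}, \cite{Pl82}), and such a wave with a convex profile between the corners was constructed in \cite{PT}. By the computer-assisted proof in \cite{Ko}, it is the only symmetric extreme wave with one crest per period.

There is also a theory of general extreme waves. Shargorodsky and Toland \cite{ST} showed that the stagnation points form a closed set of measure zero, leaving open how large this set can be. Varvaruca and Weiss \cite{VW} proved, without assuming symmetry or monotonicity, that the stagnation points of a graph are isolated corners of $120^\circ$. However, as far as we know, the Stokes wave is still the only example on deep water whose existence has been proved. In particular, it has remained open whether a minimal period can contain more than one stagnation point. Other extreme waves have been predicted numerically since 1980 (see \cite{CS}, \cite{OR} and the recent paper \cite{Se}). The subharmonic bifurcation theorem of \cite{BDT} gives smooth waves with several crests, but it does not show that the bifurcating branches lead to new extreme waves.

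Our approach resembles spatial dynamics, in which an unbounded spatial coordinate plays the role of time (see \cite{Ki}, \cite{Mi}). Kozlov and Lokharu \cite{KL} applied it to small waves on streams with counter-currents. There, each negative eigenvalue of a Sturm--Liouville problem contributes one oscillator to a reduced reversible system. One oscillator gives only the classical waves, while several give many others, including non-symmetric ones. (Periodic non-symmetric waves with vorticity were later found by another method in \cite{WYZ}.) An irrotational stream has at most one such eigenvalue, but similar oscillators occur at the corners. If time is the logarithm of the distance to a crest, as in \cite{KL2}, then the $120^\circ$ corner is an equilibrium, and its Sturm--Liouville problem has one negative eigenvalue. Thus $N$ periods of the Stokes extreme wave carry $N$ oscillators. For $N=1$ this is the formal theory of the almost-highest wave due to Longuet-Higgins and Fox \cite{LF1}, \cite{LF2}.

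We derive the reduced system rigorously for $N=2$ and $N=3$. The reduction is of Lyapunov--Schmidt type, as in other gluing constructions such as \cite{DPMW}, and it remains valid when some crests are rounded and the others stay sharp. Solving it, we obtain three infinite sequences of periodic extreme waves. In a minimal period, the waves of the first sequence have one corner and one smooth crest. Those of the second have two corners and one smooth crest. Those of the third have one corner and two smooth crests, and are not symmetric. Hence uniqueness, symmetry and convexity between corners all fail in the class of periodic extreme waves. We do not decide whether three stagnation points per minimal period can occur.

The plan is the following. Section 2 contains the formulation, the known results we use, and the dispersion equation. In Section 3 we prove the reduction, Theorem \ref{T1}. The main difficulty is to show that the linearization at the extreme wave, which is not explicit, is non-degenerate. This is done by hand in Subsection 3.2. The new waves are obtained in Section 4, Theorem \ref{T2}.

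\section{Statement of the Problem}

Let the water occupy the domain $Y<\eta(X)$, where $\eta$ is periodic and Lipschitz. We take the gravitational constant equal to one and measure $Y$ from the level of stagnation. The stream function $\psi$ is $C^1$ up to the surface and satisfies
\begin{equation}\label{phys}
\begin{aligned}
&\Delta\psi=0, && Y<\eta(X);\\
&\psi=0,\quad |\nabla\psi|^2+2Y=0, && Y=\eta(X);\\
&\nabla\psi\to(0,c), && Y\to-\infty,
\end{aligned}
\end{equation}
for some $c>0$. The stagnation points on the surface are the zeros of $\eta$, and a wave is {\it extreme} if it has one. A {\it crest} is a local maximum of $\eta$. A wave is {\it symmetric} if some translate of $\eta$ is even.

\subsection{Conformal variables}

Let $\zeta=s+it$ be the complex potential, which ranges over the half-plane $t<0$. Put $z=X+iY$ and $W=d\zeta/dz=e^F$. We seek a holomorphic $2\pi N$-periodic function $F$ with a real limit as $t\to-\infty$. On $\T=\R/2\pi N\mathbb Z$ we write $F=\tau+i\theta$ and $R=e^{3\tau}$. Then $\theta=\cH\tau$, where $\cH e^{iks}=i\operatorname{sgn}(k)e^{iks}$. An index on $F$ is inherited by $W,\tau,\theta$ and $R$. Bernoulli's condition takes Levi-Civita's form
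\begin{equation}\label{LC}
\cF(\tau):=\sin\cH\tau-e^{3\tau}\tau'=0,\qquad\text{that is,}\qquad R'=3\sin\theta .
\end{equation}
The Stokes corner flow is the non-periodic solution
\[
F_0=\tfrac13\log\tfrac{3i\zeta}2,\qquad R_0=\tfrac32|s|,\qquad \theta_0=\tfrac\pi6\operatorname{sgn}s .
\]

Conversely, let $F$ be continuous up to the boundary except at finitely many points $s_j\in\T$, where $F(\zeta)-F_0(\zeta-s_j)\to0$. Suppose that \eqref{LC} holds off these points and that $\sup|\theta|<\pi/2$. Then $z=\int e^{-F}d\zeta$ is injective, since $\Re z'>0$. By \eqref{LC} we can normalize it so that $\Im z=-e^{2\tau}/2$ on $\T$. This gives a solution of \eqref{phys} with $\eta'=-\tan\theta$. Its stagnation points are the images of the $s_j$, and they are corners of $120^\circ$.

The harmonic function $\Im F$ has normal derivative $\sin\theta/R$. Hence Schauder estimates show that a solution is smooth up to the boundary wherever it is bounded, with local bounds on all derivatives. We refer to this fact, and to its analogue for the linearized equation, as {\it local regularity}.

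The mean values of $e^{\pm F}$ are real, so every $\tau\in H^1(\T)$ satisfies
\begin{equation}\label{ident}
\int_\T e^{\tau}\cF(\tau)\,ds=\int_\T e^{-\tau}\cF(\tau)\,ds=0 .
\end{equation}
The first identity expresses the invariance of the flow force. Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$.

\subsection{Known results}

For even $2\pi$-periodic solutions, \eqref{LC} gives Nekrasov's equation
\begin{equation}\label{Nek}
\theta(s)=\frac1\pi\int_0^\pi\log\left|\frac{\sin\frac12(s+y)}{\sin\frac12(s-y)}\right|\frac{\sin\theta(y)}{R(y)}\,dy .
\end{equation}
Its counterpart on the half-line is
\begin{equation}\label{Nek2}
\theta(s)=\frac1\pi\int_0^\infty\log\left|\frac{s+y}{s-y}\right|\frac{\sin\theta(y)}{R(y)}\,dy .
\end{equation}
In both equations $R(y)=R(0)+3\int_0^y\sin\theta$. We use three published results.

(K1) There are smooth solutions of \eqref{Nek} with $R(0)>0$ arbitrarily small and $0<\theta<\pi/4$ on $(0,\pi)$. See \cite{KN}, \cite{Am} and the survey \cite{To96}.

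(K2) The only solution of \eqref{Nek2} with $R(0)=0$, $\inf\theta>0$ and $\sup\theta\le\pi/3$ is $\theta=\pi/6$. See \cite{AFT}.

(K3) Equation \eqref{Nek} has a solution $\theta_\star$ with $R_\star(0)=0$ which decreases from $\pi/6$ to $0$ on $(0,\pi]$; see \cite{PT}. Moreover, $\theta_\star=\pi/6+O(s^{3/4})$ as $s\to0+$; see \cite{AF}, where the exponent $0.8027\ldots$ is obtained.

We call the corresponding solution $F_\star$ the {\it Stokes extreme wave}. For small real $s$ it satisfies
\begin{equation}\label{star1}
|F_\star-F_0|+|s|\,|\tau_\star'-\tau_0'|\le C|s|^{3/4}.
\end{equation}
Therefore $F_\star-\frac13\log(1-e^{-i\zeta})$ has boundary values in $H^1$, and near $\zeta=0$ we have
\begin{equation}\label{star2}
F_\star-F_0=O(|\zeta|^{1/2}),\qquad F_\star'-F_0'=O(|t|^{-1/2}).
\end{equation}
The kernel in \eqref{Nek} is bounded below by a positive multiple of $\sin s\sin y$, so $\theta_\star'(\pi)<0$.

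\subsection{Dispersion equation}

The linearization of \eqref{LC} at a solution acts on holomorphic perturbations $f$ by
\[
Lf=\cos\theta\,\Im f-(R\Re f)' .
\]
The derivative is always taken off the stagnation points. For real $u$ we write $Lu$ in place of $L(u+i\cH u)$.

Let $L_0$ be the linearization at $F_0$. We put $i\zeta=e^{x+i\varphi}$, $|\varphi|\le\pi/2$, and regard $x$ as time. For $s>0$,
\[
L_0\big((i\zeta)^\beta\big)=-\tfrac{\sqrt3}2D_e(\beta)s^\beta,\qquad
L_0\big(-i(i\zeta)^\beta\big)=-\tfrac{\sqrt3}2D_o(\beta)s^\beta,
\]
where
\[
D_e=\sqrt3(1+\beta)\cos\tfrac{\pi\beta}2-\sin\tfrac{\pi\beta}2,\qquad
D_o=\sqrt3(1+\beta)\sin\tfrac{\pi\beta}2+\cos\tfrac{\pi\beta}2 .
\]
The equation $D_e=0$ goes back to \cite{Gr} and \cite{LF1}. A number $\beta\ne-1$ is a root of $D_eD_o$ exactly when $(1+\beta)^2$ is an eigenvalue of the Sturm--Liouville problem
\[
-v''=\lambda v\ \ \text{on }(-\tfrac\pi2,\tfrac\pi2),\qquad \sqrt3\,v'(\pm\tfrac\pi2)=\pm v(\pm\tfrac\pi2).
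\]
So $1+\beta$ is real or purely imaginary. There is one negative eigenvalue $-\mu^2$, given by
\[
\sqrt3\,\mu\tanh\tfrac{\pi\mu}2=1,\qquad \mu=0.714\ldots
\]
Inspecting the two axes, we find all roots in the strip $|1+\Re\beta|\le7/4$. Those of $D_e$ are $-1\pm i\mu$, and they are simple. Those of $D_o$ are $-4/3$, $-1$ and $-2/3$.

\section{Reduction to a finite dimensional system}

\subsection{The rounded corner}

We first describe a trajectory that tends to the corner along the oscillatory modes. It was computed in \cite{LF1}, and its construction as a limit is due to McLeod \cite{Mc}. We prove the properties that we need.

\begin{lemma}\label{inner}
There is a holomorphic function $F_1$ in $t<0$, smooth up to the boundary, with $\tau_1$ even, $\theta_1$ odd, $R_1'=3\sin\theta_1$, $R_1(0)=1$ and $R_1\asymp1+|s|$. It satisfies $\theta_1'(0)>0$ and
\[
0<\theta_1\le\pi/4,\qquad (R_1\cos\theta_1)'\ge0\qquad\text{for }s>0 .
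\]
For some $b_\circ\ne0$, the function $G=F_1-F_0$ has the expansion
\begin{equation}\label{G}
G(\zeta)=b_\circ(i\zeta)^{-1-i\mu}+\bar b_\circ(i\zeta)^{-1+i\mu}+O(|\zeta|^{-7/4}),\qquad|\zeta|\to\infty,
\end{equation}
which may be differentiated once.
\end{lemma}

\begin{proof}
{\it Existence.} Take a wave from (K1) and put $\nu=R(0)$. For $\sigma\le1$ the kernel of \eqref{Nek} is bounded below on $(\sigma/2,\sigma)^2$. Integrating \eqref{Nek} over $(\sigma/2,\sigma)$ thus gives $R(\sigma)\ge\sigma/C$, and so $R\asymp\nu+s$ on $(0,\pi)$.

The pressure $-|W|^2/2-Y$ is superharmonic, vanishes on the surface and is positive at large depth. Hopf's lemma gives $R\theta'<\cos\theta$. Hence
\[
(R\cos\theta)'=(3\cos\theta-R\theta')\sin\theta\ge0\quad\text{on }(0,\pi).
\]
By local regularity, $F(\nu\zeta)-\frac13\log\nu$ converges to some $F_1$ along a sequence $\nu\to0$. The kernel of \eqref{Nek} is dominated by that of \eqref{Nek2}, so $\theta_1$ solves \eqref{Nek2}. Positivity of the kernel gives $\theta_1>0$ for $s>0$, and $\theta_1'(0)>0$.

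Equation \eqref{Nek2} also gives $\theta_1(s)\ge C_l^{-1}\log\big(R_1(ls)/R_1(s)\big)$ for every $l>1$. Taking $l$ large, we find $\inf_{s\ge1}\theta_1>0$. Every limit of $\theta_1(ls)$ as $l\to\infty$ is then covered by (K2). Therefore $\theta_1\to\pi/6$ and $R_1/s\to3/2$ as $s\to+\infty$.

{\it Expansion.} Write $G(e^x)=u(x)+iw(x)$, and let a dot denote $d/dx$. Equation \eqref{LC} reads
\begin{equation}\label{udot}
3\dot u=2e^{-3u}\sin(\tfrac\pi6+w)-1 .
\end{equation}
So $h:=\sqrt3(\dot u+u)-w$ is $O(u^2+w^2)$ as $x\to+\infty$, and it is $O(|x|)$ as $x\to-\infty$. By \eqref{Nek2}, $w$ is the convolution of $\dot u$ with $\pi^{-1}\log\coth(|x|/2)$. The two-sided Laplace transform of this kernel is $\beta^{-1}\tan\frac{\pi\beta}2$.

Taking Fourier transforms of tempered distributions, we get $u=\Gamma_1*h$ and $w=\Gamma_2*h$, where $\Gamma_1$ and $\Gamma_2$ have Laplace transforms $\cos\frac{\pi\beta}2/D_e$ and $\sin\frac{\pi\beta}2/D_e$. These are holomorphic and $O(1/(1+|\beta|))$ for $|\Re\beta|\le1/2$. Hence $\Gamma=|\Gamma_1|+|\Gamma_2|$ satisfies $e^{|x|/2}\Gamma\in L^2$. The function $y=|u|+|w|$ tends to zero at $+\infty$. So for any $\epsilon>0$ there are $x_0$ and $C$ such that
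\[
y(x)\le Ce^{-x/4}+\epsilon\int_{x_0}^\infty\Gamma(x-x')y(x')\,dx',\qquad x\ge x_0 .
\]
For small $\epsilon$, iteration gives $y=O(e^{-x/4})$.

Suppose that $y=O(e^{-\alpha x})$ with $\alpha>0$. Then the transform $\hat h$ is holomorphic for $-2\alpha<\Re\beta<0$ and square integrable on vertical lines. For small $\beta_0<0$ we have
\[
G(\zeta)=\frac1{2\pi i}\int_{\Re\beta=\beta_0}\frac{(i\zeta)^\beta\,\hat h(\beta)}{D_e(\beta)}\,d\beta,
\]
because both sides are holomorphic and agree for $\zeta>0$. The integral converges absolutely, uniformly in $|\varphi|\le\pi/2$. Moving the contour to the left almost doubles $\alpha$, until the poles $-1\pm i\mu$ are crossed. After finitely many steps we obtain \eqref{G}.

By \eqref{udot}, the real part of the $x$-derivative of the remainder is $O(e^{-7x/4})$ on $\varphi=\pm\pi/2$. Schauder estimates on unit pieces of the strip give the same bound for the remainder in $C^{1/2}$ and then, using \eqref{udot} again, in $C^{1,1/2}$. Thus \eqref{G} may be differentiated.

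{\it The coefficient.} Suppose that $b_\circ=0$. One more shift of the contour gives $G=O(|\zeta|^{-5/2})$. Omitting the index $1$, put
\[
z=-\frac i2+\int_0^\zeta\frac{d\zeta}W,\qquad \Xi=\frac i4+\int_0^\zeta W\,d\zeta,\qquad \mathcal M=Wz-\frac{2\Xi}W .
\]
On the real axis $\Im z=-e^{2\tau}/2$ and $\Im\Xi=e^{4\tau}/4$. It follows that there
\[
\mathcal M=n\cos\theta+iRn',\qquad n=e^\tau\Re z-2e^{-\tau}\Re\Xi .
\]
The corresponding functions for the corner are $z_0=3\zeta/(2W_0)$, $\Xi_0=3\zeta W_0/4$ and $\mathcal M_0=0$.

The differences $z-z_0$ and $\Xi-\Xi_0$ have limits at infinity. These limits are purely imaginary by symmetry, and real by the formulas for $\Im z$ and $\Im\Xi$. So they vanish, and $\mathcal M=O(|\zeta|^{-3/2})$. Cauchy's theorem now yields
\[
0=\Im\int_\R s\mathcal M^2ds=\int_\R sR\cos\theta\,(n^2)'\,ds=-\int_\R(sR\cos\theta)'\,n^2ds .
\]
Since $(sR\cos\theta)'>0$, we get $n=0$ and $\mathcal M=0$. This contradicts $\mathcal M(0)=-i$.
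\end{proof}

For $\delta>0$ the function $F_\delta(\zeta)=F_0(\zeta)+G(\zeta/\delta)$ is also a solution, and $R_\delta(0)=\delta$. For $\delta=0$ we read $G(\zeta/\delta)$ as zero. We note that
\begin{equation}\label{Gb}
|G(\zeta)|\le C\log(1+1/|\zeta|),\qquad |\zeta G'(\zeta)|\le C/(1+|\zeta|).
\end{equation}

\subsection{Linearization}

From now on $N\in\{2,3\}$, indices $j$ are taken modulo $N$, and $\cV=\{a\in\R^N:\sum a_j=0\}$. The letter $L$ denotes the linearization at $F_\star$. In this subsection and the next we omit the star.

Put $d(s)=\operatorname{dist}(s,2\pi\mathbb Z)$ and $\cD=\{u\in L^2(\T):d\,u'\in L^2\}$. Equivalently, $u\in L^2$ and $(1-e^{-is})u\in H^1$. Hence $\cH$ is bounded on $\cD$, and the holomorphic extension of $u+i\cH u$ is $O(|\zeta-2\pi j|^{-1/2})$ near each crest.

\begin{lemma}\label{fred}
The operator $L:\cD\to L^2$ has closed range and finite dimensional kernel. If $u\in\cD$ and $d^{-3/4}Lu\in L^2$, then $|u|+|\cH u|\le Cd^{1/4}$.
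\end{lemma}

\begin{proof}
First let $u,su'\in L^2(\R)$ and $h=L_0u$. The Mellin transform $\int_0^\infty us^{-\beta-1}ds$, $\Re\beta=-1/2$, turns $\cH$ into multiplication by $\tan\frac{\pi\beta}2$ on even functions and by $-\cot\frac{\pi\beta}2$ on odd ones. So in each parity class, $u$ and $\cH u$ are obtained from $h$ by constant multiples of the multipliers $\cos\frac{\pi\beta}2/D$ and $\sin\frac{\pi\beta}2/D$, where $D$ is $D_e$ or $D_o$. These are holomorphic and $O(1/(1+|\beta|))$ for $-1/2\le\Re\beta\le1/4$. Therefore $\|u\|\le C\|h\|$. If also $|s|^{-3/4}h\in L^2$, we may move to $\Re\beta=1/4$, which gives $|u|+|\cH u|\le C|s|^{1/4}$.

Now let $u\in\cD$, and let $\chi$ be a smooth cut-off equal to one near $0$. By \eqref{star1},
\[
L_0(\chi u)=\chi Lu+O(|s|^{3/4})\big(|u|+|\cH u|+d|u'|\big)+\tfrac{\sqrt3}2\mathcal Ku .
\]
Here the middle term is supported in $\operatorname{supp}\chi$, and $\mathcal K=\cH_\R\chi-\chi\cH_\T$ is a Hilbert--Schmidt operator with a smooth kernel. Also $d|u'|\le C(|Lu|+|u|+|\cH u|)$. Summing over the crests, we bound $\|u\|_\cD$ by $C\|Lu\|$ plus compact terms. This proves the first claim.

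For the second, add to $\chi u$ a smooth function, compactly supported away from $0$, whose Hilbert transform at $0$ equals $-\mathcal Ku(0)$. This replaces $\mathcal Ku$ by a function that is $O(|s|)$, and the result on the line applies.
\end{proof}

We need some rough bounds for the Stokes extreme wave. Put
\[
r=\frac R{\cos\theta},\qquad M=3\int_0^\pi\tan\theta\,ds,\qquad I=\frac12\int_0^\pi\sin s\,\tan\theta\,ds .
\]
We use the tabulated values $\operatorname{Si}(\pi)=1.8519\ldots$, $\operatorname{Cin}(\pi)=1.6482\ldots$ and $\operatorname{Cin}(2\pi)=2.4376\ldots$, where $\operatorname{Si}(x)=\int_0^xs^{-1}\sin s\,ds$ and $\operatorname{Cin}(x)=\int_0^xs^{-1}(1-\cos s)\,ds$.

\begin{lemma}\label{bounds}
We have $0.6\,s\le r\le M$ on $(0,\pi)$, $\ 1.9\le M\le3.21$, and $I\ge\frac M{3\pi}-0.061$.
\end{lemma}

\begin{proof}
Since $\theta$ decreases, $R$ is concave and $r(s)\le3\int_0^s\tan\theta\le M$. Moreover, $\tau'=\sin\theta/R$ is positive, decreasing and at most $1/(3s)$. The sine coefficients of $\theta=\cH\tau$ therefore satisfy
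\[
c_n=\frac2{\pi n}\int_0^\pi\tau'\sin ns\,ds\le\frac2{\pi n}\int_0^{\pi/n}\frac{\sin ns}{3s}\,ds=\frac{2\operatorname{Si}(\pi)}{3\pi n}.
\]
So $\int_0^\pi\theta=\sum_{n\text{ odd}}2c_n/n\le\frac\pi6\operatorname{Si}(\pi)$. As $\tan\theta\le2\sqrt3\,\theta/\pi$, we get $M\le\sqrt3\operatorname{Si}(\pi)<3.21$.

Put $y=\pi R/3$ and $\ell(y)=y-1-\log y\ge0$. Then $3\theta\le y'$ and $3\tau'=y'/y$. The identity $\int_0^\pi(\theta-\tau')\sin s\,ds=0$ gives $\int_0^\pi(\ell(y))'\sin s\,ds\ge0$. Hence $y(\pi)>1$, and an integration by parts shows that
\[
\max_{[\pi/2,\pi]}\ell(y)\ge\int_0^{\pi/2}\ell(y)\cos s\,ds .
\]
Since $y\le\pi s/2$, the right-hand side is at least
\[
\frac2\pi\int_0^1\ell(\xi)\Big(1-\frac{2\xi^2}{\pi^2}\Big)d\xi=\frac1\pi-\frac1{9\pi^3}>0.31 .
\]
By concavity $y\ge1/2$ on $[\pi/2,\pi]$, while $\ell\le1-\log2<0.31$ on $[1/2,2]$. Therefore $y(\pi)>2$. This gives $M\ge R(\pi)>6/\pi>1.9$ and $r\ge R\ge6s/\pi^2\ge0.6\,s$.

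Finally, $1-\cos s-2s/\pi\ge-0.211$ on $[0,\pi]$. Hence
\[
2I-\frac{2M}{3\pi}=\int_0^\pi\Big(1-\cos s-\frac{2s}\pi\Big)(-\tan\theta)'\,ds\ge-\frac{0.211}{\sqrt3}>-0.122 . \qedhere
\]
\end{proof}

A displacement $a\in\cV$ of the crests will be described by the Fej\'er interpolant
\[
A(s)=\sum_ja_j\frac{\sin^2(s/2)}{N^2\sin^2\big((s-2\pi j)/2N\big)},\qquad A(2\pi j)=a_j .
\]
Put $\sS=\sin(s/2)$ and $\sC=\cos(s/2)$. We can write $a_j=\Re(\alpha e^{2\pi ijk})$ with $k=1/N$, and then $A=\Re\big(\alpha[(1-k)e^{iks}+ke^{i(k-1)s}]\big)$. Consequently
\begin{equation}\label{AE}
A'=\sS E,\qquad E=-2k(1-k)\Re(\alpha e^{-i\kappa s}),\qquad \kappa=\tfrac12-\tfrac1N\in\{0,\tfrac16\}.
\end{equation}
The next lemma says that, to first order, the corners cannot be displaced while all of them stay sharp.

\begin{lemma}\label{rigid}
If $u\in\cD$, $a\in\cV$ and $Lu=A'\sin\theta$, then $a=0$ and $u=0$.
\end{lemma}

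\begin{proof}
We begin with an identity of Rellich type. Let $w=\cH u$ and $\omega=\cot(s/2)$, and let $\bar u$ be the mean of $u$. By Lemma \ref{fred}, $u$ and $w$ are $O(d^{1/4})$. So $(u+iw)^2\cot(\zeta/2)$ lies in the Hardy class with exponent one, and its value at $t=-\infty$ is $i\bar u^2$. Thus $\int_\T\omega uw=\pi N\bar u^2$. We multiply the equation by $\omega u/\cos\theta$ and integrate by parts to get
\begin{equation}\label{rel}
\int_\T Pu^2\,ds+\int_\T uE\sC\tan\theta\,ds=\pi N\bar u^2 .
\end{equation}
Here $P=-\frac12R^2\big(\omega/(R\cos\theta)\big)'=P_0+P_1+P_2$, with
\[
P_0=\frac r{4\sS^2},\qquad P_1=\frac32\,\omega\tan\theta,\qquad P_2=-\frac12R\omega(\sec\theta)' .
\]
By (K3), these three functions are non-negative, even and $2\pi$-periodic.

Suppose that $a=0$. By Lemma \ref{bounds}, $\int_0^\pi P^{-1}\le\frac{10}3\operatorname{Cin}(\pi)<2\pi$. The Cauchy--Schwarz inequality gives
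\[
\pi N\bar u^2\le\frac1{2\pi}\int_0^\pi P^{-1}ds\int_\T Pu^2ds,
\]
so \eqref{rel} forces $u=0$. Thus $L$ is injective.

Suppose that $a\ne0$, so that $E\not\equiv0$. The $N$ translates of $A'$ by multiples of $2\pi$ sum to zero. By injectivity the same holds for $u$, and so $\bar u=0$. We multiply the equation by $\sC E/\cos\theta$ and use $\cH(\sC E)=-\sS E$. This gives
\[
\int_\T\sS\sC E^2\tan\theta\,ds=\int_\T u\,(\Upsilon-2\sS EP_2)\,ds,\qquad \Upsilon=\sS\Big(1-\frac r2\Big)E+r\sC E' .
\]
Now subtract three times \eqref{rel} from the right-hand side, and note that $3\sC\tan\theta=2\sS P_1$. Completing the squares, we obtain
\[
\begin{aligned}
\int_\T\sS\sC E^2\tan\theta\,ds&=\int_\T\Big(u\Upsilon-3P_0u^2-(P_1+P_2)(2\sS Eu+3u^2)\Big)ds\\
&\le\int_\T\Big(\frac{\Upsilon^2}{12P_0}+\frac13(P_1+P_2)\sS^2E^2\Big)ds .
\end{aligned}
\]
The term with $P_1$ equals half of the left-hand side. When integrated against $2\pi$-periodic functions, $E^2$, $EE'$ and $E'^2$ may be replaced by their means, which are in the ratio $1:0:\kappa^2$. Hence
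\begin{equation}\label{key}
6I\le\int_0^\pi\Big(\sS^4\frac{(2-r)^2}r+\kappa^2r\sin^2s+4\sS^2P_2\Big)ds .
\end{equation}

We estimate the three terms. On $(0,\pi)$ we have $(R\sin s)'\le3\sin s$ and $\sec\theta-1\le\tan\frac\pi{12}\tan\theta$. Therefore
\[
\int_0^\pi4\sS^2P_2\,ds=\int_0^\pi(R\sin s)'(\sec\theta-1)\,ds\le1.61\,I .
\]
The second term in \eqref{key} contributes at most $\pi M/72$. On the set where $r\ge2$, the first term contributes at most $\frac{3\pi}8(M-2)_+^2/M$. On the set where $r\le2$, it contributes at most
\[
\begin{aligned}
\int_0^\pi\sS^4\frac{(2-0.6s)^2}{0.6s}\,ds
&=\frac{20}3\Big(\frac{\operatorname{Cin}(\pi)}2-\frac{\operatorname{Cin}(2\pi)}8\Big)-\frac{3\pi}2+\frac35\Big(\frac{3\pi^2}{16}+1\Big)\\
&<0.47 .
\end{aligned}
\]
With Lemma \ref{bounds}, we conclude that
\[
4.39\Big(\frac M{3\pi}-0.061\Big)\le0.47+\frac{3\pi}8\frac{(M-2)_+^2}M+\frac{\pi M}{72}.
\]
At $M=1.9$ the left side exceeds $0.61$ and the right side is below $0.56$. At $M=3.21$ the left side exceeds $1.22$ and the right side is below $1.15$. The right side is convex in $M$, so the inequality fails on all of $[1.9,3.21]$. This is a contradiction.
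\end{proof}

\subsection{Spectral decomposition}

Let $\cN\subset L^2$ be the orthogonal complement of $L\cD$. Then $\cN=\cN_0\oplus\cN_1$, where $\cN_0$ consists of $2\pi$-periodic functions and $\cN_1$ of functions whose $N$ translates sum to zero. For $u\in\cD$, integration by parts gives
\[
\langle Lu,e^{\pm\tau}\rangle=\Im\int_\T e^{\pm F}(u+i\cH u)\,ds=0,
\]
because both factors are square integrable Hardy functions with real means. Thus $e^{\pm\tau}\in\cN_0$.

After complexification, $L$ splits along the $N$ eigenspaces of the translation by $2\pi$. Multiplication by $e^{iks}$, $k=j/N$, maps the $2\pi$-periodic eigenspace onto the others. The operator $e^{-iks}Le^{iks}-L$ is the sum of $-ikR$ and an operator of finite rank, so it is compact from $\cD$ to $L^2$. By Lemma \ref{fred}, all $N$ parts of $L$ therefore have the same semi-Fredholm index. They are injective by Lemma \ref{rigid}. Consequently
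\begin{equation}\label{dim}
\dim\cN=N\dim\cN_0\ge2N .
\end{equation}
Equality will follow in Subsection 3.6.

Next we switch on the oscillators. Put $s_j=2\pi j+a_j$ and
\[
T(\zeta)=2N\tan\frac\zeta{2N},\qquad p_j(\zeta)=\frac q{q_j}\prod_{l\ne j}\frac{q-q_l}{q_j-q_l},
\]
where $q=e^{-i\zeta/N}$ and $q_j=e^{-is_j/N}$. For $b\in\mathbb C^N$ we define, taking $a=0$ in $p_j$ and writing $T_j=T(\zeta-2\pi j)$,
\[
f_b=\sum_jp_j\big[b_j(iT_j)^{-1-i\mu}+\bar b_j(iT_j)^{-1+i\mu}\big].
\]
This function is Lipschitz near the poles of $T_j$, apart from its singularities at the crests. Its singular parts are annihilated by $L_0$. So \eqref{star1} gives $Lf_b=O(d^{-1/4})\in L^2$.

Let $B(a,b)$ be the orthogonal projection of $A'\sin\theta+Lf_b$ onto $\cN_1$. The following lemma reflects the conservation of the symplectic form.

\begin{lemma}\label{iso}
If $(a,b)$ and $(\tilde a,\tilde b)$ belong to $\cV\times(\cV+i\cV)$ and are annihilated by $B$, then $\Im\sum_j\bar b_j\tilde b_j=0$.
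\end{lemma}

\begin{proof}
The translates of $A'\sin\theta+Lf_b$ sum to zero. So this function is orthogonal to all of $\cN$, and it equals $-Lu$ for some $u\in\cD$. Since $L(AF')=-A'\sin\theta$, the holomorphic function
\[
f=f_b+u+i\cH u-AF'
\]
satisfies $Lf=0$. It is smooth off the crests. Its translates sum to zero, and it decays exponentially as $t\to-\infty$. Taking the $j$th crest as the origin, we have by \eqref{star2}
\[
f=-\frac{a_j}{3\zeta}+b_j(i\zeta)^{-1-i\mu}+\bar b_j(i\zeta)^{-1+i\mu}+O(|t|^{-1/2}).
\]
On the real axis, the real part of the remainder is $O(|s|^{-1/2})$.

Put $Z=-\int_{-i\infty}^\zeta f/W\,d\zeta$. The equation $Lf=0$ says that $\Im Z+e^{2\tau}\Re f$ is constant between consecutive crests. Near the $j$th crest, we integrate along the imaginary axis and then along circles. This shows that $Z$ is the sum of a constant $z_j$, powers with exponents $-\frac13$ and $-\frac13\pm i\mu$, and a term $O(|\zeta|^{1/6})$. The function $e^{2\tau}\Re f$ has a similar expansion without a constant term.

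A non-zero combination of these powers is unbounded. Hence $\Im Z+e^{2\tau}\Re f=\Im z_j$ on both sides of the crest. So this function is one constant on $\T$. The constant is zero, because the translates sum to zero.

Let $\Phi=WZ$ and $v=\Im\Phi$; this is a form of Plotnikov's transformation \cite{Pl92}. From $\Phi'=F'\Phi-f$ and $\Im Z=-e^{2\tau}\Re f$ we get
\begin{equation}\label{robin}
v_t=\Re\Phi'=\Big(\frac{\cos\theta}R-\theta'\Big)v\qquad\text{for }t=0 .
\end{equation}
Near the $j$th crest, with $b_j'=b_j/(\frac13+i\mu)$,
\[
\Phi=-a_j-i\big[b_j'(i\zeta)^{-i\mu}+\overline{b_j'}(i\zeta)^{i\mu}\big]+O(|\zeta|^{1/3}).
\]
In the variables $i\zeta=e^{x+i\varphi}$ this means
\[
v=-2\cosh(\mu\varphi)\Re(b_j'e^{-i\mu x})+O(e^{x/3}).
\]
By $\Phi'=F'\Phi-f$, this expansion may be differentiated in $x$, with an error $O(e^{x/3}(\cos\varphi)^{-1/2})$.

Apply Green's formula to $v$ and $\tilde v$ in one period, with half-discs of radius $e^x$ about the crests removed. By \eqref{robin}, only the semicircles contribute. As $x\to-\infty$ we obtain
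\[
0=\sum_j\int_{-\pi/2}^{\pi/2}(v\tilde v_x-\tilde vv_x)\,d\varphi\ \longrightarrow\ \frac{4\mu}{\frac19+\mu^2}\int_{-\pi/2}^{\pi/2}\cosh^2(\mu\varphi)\,d\varphi\ \Im\sum_j\bar b_j\tilde b_j . \qedhere
\]
\end{proof}

\subsection{Main result}

The unknowns of the reduced system are the displacements $a\in\cV$ and the scales $\delta\in[0,\infty)^N$ at which the crests are rounded. We put $\eps=|\delta|+|a|$ and denote by $\Pi$ the orthogonal projection of $\R^N$ onto $\cV$. The reverser is
\begin{equation}\label{rev}
(\delta_j,a_j)\mapsto(\delta_{-j},-a_{-j}).
\end{equation}

\begin{theorem}\label{T1}
Let $N\in\{2,3\}$. There exist $\eps_0>0$, $\phi_0\in\R$, a real-linear map $\mathcal A:\mathbb C^N\to\cV$, and continuous $\cV$-valued functions $g_1,g_2$ of $(\delta,a)$, defined for $\eps\le\eps_0$, with the following properties.

1) We have $|g_1|+|g_2|=o(\eps)$ as $\eps\to0$.

2) Let $\Lambda(x)=x\sin(\mu\log x+\phi_0)$ and $\Lambda(0)=0$. Every solution of
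\begin{equation}\label{red}
\begin{aligned}
a-\mathcal A\big(\delta_0^{1+i\mu},\dots,\delta_{N-1}^{1+i\mu}\big)&=g_1(\delta,a),\\
\Pi\big(\Lambda(\delta_0),\dots,\Lambda(\delta_{N-1})\big)&=g_2(\delta,a)
\end{aligned}
\end{equation}
generates a periodic solution of \eqref{phys} with exactly $N$ crests in a period. The $j$th crest has height $-\frac12\delta_j^{2/3}$. It is a stagnation point with a corner of $120^\circ$ if $\delta_j=0$. At all other points the surface is smooth and not stagnant. As $\eps\to0$, the profiles converge locally uniformly to that of the Stokes extreme wave.

3) The system is reversible: under \eqref{rev}, both sides of the first equation transform like $a$, and both sides of the second transform like $\delta$. Solutions fixed by \eqref{rev} generate symmetric waves.
\end{theorem}

The next three subsections contain the proof.

\subsection{Approximate solutions}

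We move the crests to the points $s_j$ by a diffeomorphism $m$ of $\T$, defined by
\[
\cot\frac{m(s)}2=\frac1N\sum_j\cot\frac{s-s_j}{2N},\qquad m(s_j)=2\pi j .
\]
It is analytic in $(s,a)$, with $m'(s_j)=1$ and $m=s-A+O(|a|^2)$. The right-hand side extends to $t<0$, has positive imaginary part there, and tends to $i$ as $t\to-\infty$. Since $F_\star$ is a holomorphic function of $\cot(\zeta/2)$, the function $F_\star\circ m$ extends holomorphically with the same limit as $F_\star$. We put
\[
F^{\rm ap}=F_\star\circ m+U,\qquad U=\sum_jp_j(\zeta)\,G\Big(\frac{T(\zeta-s_j)}{\delta_j}\Big).
\]
Then $\theta^{\rm ap}=\cH\tau^{\rm ap}$. We also introduce the weight $\rho(s)=\min_j(\delta_j+|s-s_j|)$, with distances taken in $\T$.

The arcs $|s-s_j|\le4$ cover $\T$. On such an arc we take $s_j$ as the origin and put $\hat F=F_{\delta_j}\circ T$. By \eqref{star1} and \eqref{Gb},
\begin{equation}\label{J}
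F^{\rm ap}=\hat F+J,\qquad |J|+|s|\,|\Re J'|\le C|s|^{3/4}.
\end{equation}
In particular $R^{\rm ap}\asymp\hat R\asymp\rho$. Here and below, constants do not depend on $(\delta,a)$. Moreover,
\begin{equation}\label{coef}
|\theta^{\rm ap}-\theta_\star\circ m|+\rho^{-1}|R^{\rm ap}-R_\star\circ m|\le C(\delta_j/\rho+\eps).
\end{equation}

\begin{lemma}\label{resid}
On the $j$th arc, $|\cF(\tau^{\rm ap})|\le C(\delta_j|s|^{-1/4}+\eps|s|)$. Furthermore, with $b_j=b_\circ\delta_j^{1+i\mu}$,
\begin{equation}\label{exp}
\|\cF(\tau^{\rm ap})-A'\sin\theta_\star-Lf_b\|=o(\eps).
\end{equation}
\end{lemma}

\begin{proof}
For $|s|\le\delta_j$, the bound follows from \eqref{J} and the formula
\[
\cF(\tau^{\rm ap})=\sin(\hat\theta+\Im J)-e^{3\Re J}\big(T'\sin\hat\theta+\hat R\Re J'\big).
\]
For $|s|\ge\delta_j$ we introduce the smooth function
\[
\mathcal G(\theta,k;\xi)=\sin(\theta+\xi_3)-e^{3\xi_1}(\sin\theta+k\xi_2).
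\]
Since $m'=1+O(\eps|s|)$, we have
\[
\cF(\tau^{\rm ap})=\mathcal G\big(\theta_\star\circ m,\,s^{-1}R_\star\circ m;\,\xi\big)+O(\eps|s|),\qquad \xi=(\Re U,\,s\Re U',\,\Im U).
\]
Let $\xi^0$ be the value of $(\Re G,\zeta\Re G',\Im G)$ at $\zeta=T(s)/\delta_j$. Then $\xi^0=O(\delta_j/|s|)$. Also $\xi-\xi^0=O(\delta_j+\eps|s|)$, because $p_j=1$ and the other $p_l$ vanish at the origin.

The function $\mathcal G$ vanishes for $\xi=0$, so its derivatives in $(\theta,k)$ are $O(|\xi|)$. It also vanishes at $(\theta_0,R_0/s;\xi^0)$, because $F_1$ is a solution. The first two arguments above differ from $(\theta_0,R_0/s)$ by $O(|s|^{3/4})$. This proves the bound.

By \eqref{G} and Taylor's formula, the function in \eqref{exp} is uniformly $o(\eps)$ outside any neighbourhood of $\pi\mathbb Z$. By the bound just proved, its $L^2$ norm over a neighbourhood of radius $\sigma$ is at most $C\eps\sigma^{1/4}$. This gives \eqref{exp}.
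\end{proof}

\subsection{A uniform estimate}

Fix $\gamma\in(0,1/8]$ so small that $2|s|\tan\pi\gamma\le R_1(s)$ on $\R$. The same inequality then holds for every $R_\delta$, $\delta\ge0$, and for $\hat R$. Let $\cY$ be the space with norm $\|h\|_\cY=\|\rho^{-1/2-\gamma}h\|$. Let $\cX$ consist of the absolutely continuous functions on $\T$ with
\[
\|u\|_\cX:=\|\rho u'\|_\cY<\infty,\qquad u(s_j)=\cH u(s_j)=0\quad\text{for all }j .
\]
The weights $\rho^{1-2\gamma}$ satisfy Muckenhoupt's $A_2$ condition uniformly, so $\|\rho(\cH u)'\|_\cY\le C\|u\|_\cX$. The Hardy and Cauchy--Schwarz inequalities now give
\begin{equation}\label{emb}
\|u\|_\cY+\|\cH u\|_\cY+\|u\|_{C^\gamma}+\|\cH u\|_{C^\gamma}\le C\|u\|_\cX .
\end{equation}
We consider the operator
\[
L^{\rm ap}u=\cos\theta^{\rm ap}\,\cH u-3u\sin\theta^{\rm ap}-R^{\rm ap}u' .
\]

\begin{lemma}\label{unif}
Let $\cN'\subset\cN$ be finite dimensional. Let $\chi\ge0$ be a smooth, even, $2\pi$-periodic function which vanishes near $2\pi\mathbb Z$ and satisfies $\langle\chi n,n\rangle>0$ for $n\in\cN'\setminus\{0\}$. Then for small $\eps$,
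\[
\|u\|_\cX+\|n\|\le C\|L^{\rm ap}u-\chi n\|_\cY,\qquad u\in\cX,\ n\in\cN' .
\]
\end{lemma}

\begin{proof}
Let $w=\cH u$ and $f=u+iw$. We first show that
\begin{equation}\label{apr}
\|u\|_\cX\le C\big(\|L^{\rm ap}u\|_\cY+\|f\|_\infty\big).
\end{equation}
Take $s_j$ as the origin and let $\varpi=\zeta^{-1}(\delta_j+i\zeta)^{-2\gamma}$. On the real axis $\varpi=\varpi_1-i\varpi_2$, where
\[
\varpi_1=\frac{\cos\big(2\gamma\arg(\delta_j+is)\big)}{s\,|\delta_j+is|^{2\gamma}},\qquad
\varpi_2=\frac{\sin\big(2\gamma\arg(\delta_j+is)\big)}{s\,|\delta_j+is|^{2\gamma}} .
\]
The function $f$ is bounded and holomorphic in $t<0$, and $f^2\varpi$ is integrable on $\R$. So $f^2\varpi$ lies in the Hardy class with exponent one, and its integral vanishes. Taking imaginary parts, we get
\[
\int_{-1}^12uw\varpi_1\,ds=\int_{-1}^1(u^2-w^2)\varpi_2\,ds+O(\|f\|_\infty^2).
\]

Put $h=w\cos\hat\theta-(\hat Ru)'$. We multiply by $2u\varpi_1/\cos\hat\theta$ and integrate by parts. The boundary terms at $0$ vanish, because $u=o(|s|^{1/2})$ if $\delta_j>0$, and $u=o(|s|^\gamma)$ if $\delta_j=0$. Hence
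\[
\int_{-1}^1\Big[-(\hat Ru)^2\Big(\frac{\varpi_1}{\hat R\cos\hat\theta}\Big)'-\varpi_2u^2+\varpi_2w^2\Big]ds\le C\int_{-1}^1|\varpi_1uh|\,ds+C\|f\|_\infty^2 .
\]
By Lemma \ref{inner}, the positive function $s\varpi_1/(\hat R\cos\hat\theta)$ is non-increasing in $|s|$. So the first term in the bracket is at least $\hat R|\varpi_1|u^2/|s|$. The second term removes at most half of this, since $\varpi_2\le|\varpi_1|\tan\pi\gamma$.

On $(-1,1)$ we have $|s\varpi_1|\asymp\rho^{-2\gamma}$ and $\varpi_2\asymp\rho^{-1-2\gamma}$. The Cauchy--Schwarz inequality thus gives
\[
\int_{-1}^1\rho^{-1-2\gamma}(u^2+w^2)\,ds\le C\int_{-1}^1\rho^{-1-2\gamma}h^2\,ds+C\|f\|_\infty^2 .
\]
By \eqref{J}, $h=(\hat R/R^{\rm ap})L^{\rm ap}u+O(|s|^{3/4}|f|)$. Also $\rho|u'|\le C(|L^{\rm ap}u|+|f|)$. This proves \eqref{apr}.

If the lemma fails, there is a sequence with $\eps\to0$, $\|u\|_\cX+\|n\|=1$ and $\|L^{\rm ap}u-\chi n\|_\cY\to0$. By \eqref{emb}, along a subsequence $n$ converges, $f$ converges uniformly, and $u'$ converges weakly away from $2\pi\mathbb Z$. The limits satisfy $u_\infty\in\cD$ and $Lu_\infty=\chi n_\infty$. Pairing with $n_\infty$ gives $n_\infty=0$, and then $u_\infty=0$ by Lemma \ref{rigid}. Now \eqref{apr} yields $\|u\|_\cX\to0$, a contradiction.
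\end{proof}

Suppose that all $\delta_j$ are positive. Then $L^{\rm ap}:H^1\to L^2$ is Fredholm of index zero, and $\cX$ has codimension at most $2N$ in $H^1$. So the injective map $(u,n)\mapsto L^{\rm ap}u-\chi n$ has index at least $\dim\cN'-2N$. It follows that $\dim\cN'\le2N$. With \eqref{dim}, this gives
\[
\cN_0=\operatorname{span}\{e^{\tau_\star},e^{-\tau_\star}\},\qquad \dim\cN_1=2N-2 .
\]
We now fix $\cN'=\cN$ and $\chi$. The above map is an isomorphism $\cX\times\cN\to\cY$ whenever all $\delta_j$ are positive.

\subsection{Proof of Theorem \protect\ref{T1}}

{\it The auxiliary equation.} We solve
\begin{equation}\label{aux}
\cF(\tau^{\rm ap}+u)=\chi n,\qquad u\in\cX,\ n\in\cN .
\end{equation}
The left-hand side equals $e^{3u}\cF(\tau^{\rm ap})+L^{\rm ap}u+Q(u)$, where
\[
Q(u)=\sin(\theta^{\rm ap}+\cH u)-e^{3u}\big(\sin\theta^{\rm ap}+R^{\rm ap}u'\big)-L^{\rm ap}u .
\]
We have $Q(0)=0$. By \eqref{emb}, on the unit ball of $\cX$,
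\[
\|Q(u)-Q(\tilde u)\|_\cY\le C\big(\|u\|_\cX+\|\tilde u\|_\cX\big)\|u-\tilde u\|_\cX .
\]
Lemma \ref{resid} gives $\|\cF(\tau^{\rm ap})\|_\cY\le C\eps^{3/4-\gamma}$. Hence, by Lemma \ref{unif}, equation \eqref{aux} has at most one solution in a ball of fixed small radius. If all $\delta_j$ are positive, the contraction principle provides a solution with
\begin{equation}\label{size}
\|u\|_\cX+\|n\|\le C\eps^{3/4-\gamma}.
\end{equation}

Consider such solutions for a convergent sequence of parameters. Along a subsequence, $n$ converges, $u$ and $\cH u$ converge uniformly, and $u'$ converges weakly away from the limiting points $s_j$. The limit lies in the limiting space $\cX$ and satisfies \eqref{aux} and \eqref{size}. Thus a solution also exists when some $\delta_j$ vanish.

The same argument and uniqueness show that $n$ depends continuously on $(\delta,a)$. Uniqueness also shows that \eqref{rev} replaces $\tau=\tau^{\rm ap}+u$ by $\tau(-s)$, and $n$ by $-n(-s)$.

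Let $\mathcal R(\delta,a)$ be the projection of $\chi n$ onto $\cN_1$. If $\mathcal R=0$, then $n\in\cN_0$. By \eqref{ident}, and by continuity when some $\delta_j$ vanish, $\langle\chi n,e^{\pm\tau}\rangle=0$. Since $\tau\to\tau_\star$ uniformly on $\operatorname{supp}\chi$, this forces $n=0$ for small $\eps$. Therefore $\mathcal R=0$ implies \eqref{LC}.

{\it Expansion of $\mathcal R$.} By \eqref{size} and Lemma \ref{resid}, both $Q(u)$ and $(e^{3u}-1)\cF(\tau^{\rm ap})$ are $O(\eps^{5/4})$ in $L^2$. Write $u=v\circ m$, where $v\in\cD$. The difference $\cH u-(\cH v)\circ m$ is given by an integral operator whose kernel is $O(|a|)$. Together with \eqref{coef}, this gives
\[
\|L^{\rm ap}u-(Lv)\circ m\|\le C\eps^{1/2+\gamma}\|u\|_\cX\le C\eps^{5/4}.
\]
For $\tilde n\in\cN$, the function $m'\,\tilde n\circ m$ is orthogonal to $(Lv)\circ m$, and it tends to $\tilde n$ in $L^2$ as $a\to0$. We pair \eqref{aux} with these functions and use \eqref{exp}. This shows first that $\|n\|=O(\eps)$, and then that
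\begin{equation}\label{RB}
\mathcal R(\delta,a)=B(a,b)+o(\eps),\qquad b_j=b_\circ\delta_j^{1+i\mu}.
\end{equation}

{\it The structure of $B$.} If all $b_j$ are equal, then $f_b$ is $2\pi$-periodic and $B(0,b)=0$. It remains to study $B$ on $\cV\times(\cV+i\cV)$, which has dimension $3(N-1)$. The kernel there has dimension at least $N-1$. By Lemma \ref{rigid}, it projects injectively onto a real subspace $\mathcal L\subset\cV+i\cV$. By Lemma \ref{iso}, $\mathcal L$ is isotropic, so its dimension is at most $N-1$. Hence $\dim\mathcal L=N-1$, and $B$ is onto $\cN_1$.

The map $B$ is equivariant under the translation by $2\pi$ and under the reflection $(a_j,b_j)\mapsto(-a_{-j},b_{-j})$. Since $N\le3$, the space $\mathcal L$ is therefore invariant under all permutations of the coordinates. Take $b\in\mathcal L$ with $b_0\ne b_1$, and subtract from it the vector with these two entries exchanged. Permuting the result, we find that $\mathcal L=(b_0-b_1)\cV$.

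So the kernel is $\{(\mathcal A_0x,e^{i\phi}x):x\in\cV\}$ for some $\phi\in\R$ and some equivariant linear map $\mathcal A_0$. Two linear surjections with the same kernel differ by an isomorphism. Hence there is an equivariant isomorphism $\Theta:\cN_1\to\cV\times\cV$ such that
\[
\Theta B(a,b)=\Big(a-\mathcal A_0\Pi\Re(e^{-i\phi}b),\ |b_\circ|^{-1}\Pi\Im(e^{-i\phi}b)\Big).
\]
By \eqref{RB}, the equation $\Theta\mathcal R=0$ has the form \eqref{red} with $\phi_0=\arg b_\circ-\phi$. Properties 1) and 3) follow.

{\it The shape of the wave.} Let $\mathcal R=0$. By \eqref{J} and \eqref{emb}, near $s_j$ we have
\[
F=F_{\delta_j}\big(T(s-s_j)\big)+O(|s-s_j|^\gamma).
\]
Away from $2\pi\mathbb Z$ we have $F\to F_\star$ uniformly as $\eps\to0$. Thus $\sup|\theta|<\pi/2$ and $R(s_j)=\delta_j$. Subsection 2.1 now gives a solution of \eqref{phys} with the stated heights, corners and smoothness. The profiles converge because $|e^{-F}|\le C\rho^{-1/3}$ is uniformly integrable.

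It remains to count the crests. Fix a small $\sigma>0$. For $\delta_j<|s-s_j|\le\sigma$, the angle $\theta$ has the sign of $s-s_j$, because $\inf_{s\ge1}\theta_1>0$. If $\delta_j>0$, local regularity shows that $\theta(s_j+\delta_j\,\cdot)$ is close to $\theta_1$ in $C^1[-1,1]$. So it has exactly one zero there, which is at the origin. Outside the $\sigma$-neighbourhoods of the $s_j$, the function $\theta$ is $C^1$-close to $\theta_\star$, whose zeros are simple and lie at odd multiples of $\pi$. Hence the crests are exactly the images of the points $s_j$. \qed

\section{New waves of extreme form}

The solution $(\delta,a)=0$ of \eqref{red} gives the Stokes extreme wave. Other extreme waves arise when some, but not all, of the $\delta_j$ vanish. This is possible because $\Lambda$ has infinitely many zeros. We call two waves distinct if they are not related by a translation, a reflection and a dilation.

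\begin{theorem}\label{T2}
Problem \eqref{phys} has infinitely many distinct periodic extreme solutions of each of the following kinds:

(i) symmetric waves with exactly one stagnation point and one smooth crest per minimal period;

(ii) symmetric waves with exactly two stagnation points and one smooth crest per minimal period;

(iii) non-symmetric waves with exactly one stagnation point and two smooth crests per minimal period.

In each case the waves form a sequence converging to the Stokes extreme wave. If $h_n$ is the distance of the lowest crest of the $n$th wave from the level of stagnation, divided by the wavelength, then $h_{n+1}/h_n\to e^{-2\pi/(3\mu)}$.
\end{theorem}

In particular, each of these profiles fails to be convex between some pair of consecutive corners.

\begin{proof}
The positive zeros of $\Lambda$ are $x_n=e^{-(\phi_0+\pi n)/\mu}$. They satisfy
\[
x_n^{i\mu}=(-1)^ne^{-i\phi_0},\qquad \Lambda(x_n\lambda)=(-1)^nx_n\lambda\sin(\mu\log\lambda).
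\]

For (i) we take $N=2$, and for (ii) we take $N=3$. Let $e_0,\dots,e_{N-1}$ be the standard basis. We put $\delta=x_n\lambda e_0$ and $a=x_n\alpha$, where $\alpha_j=-\alpha_{-j}$. Such points are fixed by \eqref{rev}. By reversibility, the first equation in \eqref{red} takes values in the space of these $\alpha$, which has dimension $N-2$. The second takes values in the line spanned by $\Pi e_0$. After division by $x_n$, the system becomes
\[
\alpha-(-1)^n\mathcal A\big(e^{-i\phi_0}\lambda^{1+i\mu}e_0\big)=o(1),\qquad \lambda\sin(\mu\log\lambda)=o(1).
\]
The errors are continuous and tend to zero as $n\to\infty$, uniformly on bounded sets.

These are $N-1$ equations in $N-1$ unknowns. For each parity of $n$, the limiting system has a non-degenerate solution with $\lambda=1$. By the Brouwer degree, \eqref{red} has a solution with $\lambda=1+o(1)$ for all large $n$. Theorem \ref{T1} gives a symmetric wave with $N-1$ stagnation points and one smooth crest in a period. This period is minimal, because it contains only one smooth crest.

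For (iii) we take $N=3$, $\delta=x_n(0,\lambda_1,\lambda_2)$ and $a=x_n\alpha$ with $\alpha\in\cV$. Since $\Lambda(\delta_0)=0$, the second equation in \eqref{red} is equivalent to
\[
\lambda_1\sin(\mu\log\lambda_1)=o(1),\qquad \lambda_2\sin(\mu\log\lambda_2)=o(1).
\]
The first equation again expresses $\alpha$ through $\lambda_1$ and $\lambda_2$, up to $o(1)$. The limiting system has a non-degenerate solution with $(\lambda_1,\lambda_2)=(1,e^{-\pi/\mu})$, which persists for large $n$.

The resulting wave has three crests of different heights in a period, and the highest one is a stagnation point. So the period is minimal. A reflection reverses the cyclic order of three different heights, and therefore the wave is not symmetric.

In all three cases the lowest crest has height $-\frac12x_n^{2/3}(1+o(1))$, and the wavelength has a positive limit. This gives the limit of $h_{n+1}/h_n$. Since $h_n$ is unchanged by translations, reflections and dilations, the waves are distinct for large $n$.
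\end{proof}

\end{document}
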